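\documentclass[12pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage[round]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathptmx}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\one}{\mathbf{1}}
\newcommand{\PE}{\varphi^{\mathsf{PE}}}
\newcommand{\PR}{\varphi^{\mathsf{PR}}}

\begin{document}

\title{Trembles from choices: an axiomatization of\\ perfect and proper equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Selten's perfect equilibrium and Myerson's proper equilibrium are characterized axiomatically on the class of all finite games. No axiom mentions beliefs, perturbations or limits. Three axioms, called small worlds, pooling consistency and independence of irrelevant players, force a refinement of Nash equilibrium to select only perfect equilibria. With a fourth axiom, on delegation, it must select all of them. Weakening the fourth axiom and adding a form of contraction consistency yields exactly the proper equilibria. The main step is to show that the bets accepted by outside observers order a ring that has the intermediate value property. Common and independent trembles are then recovered from this ring.

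\bigskip
JEL CLASSIFICATION: C72
\end{abstract}

\section{Introduction}
The axiomatic method has given several foundations for Nash equilibrium, most recently the choice-based one of \citet{crescenzi}. What these results say about refinements is negative. Crescenzi shows that, on his domain, a strict refinement must give up one of two of his axioms, and the theorems of \citet{norde} and \citet{brandlbrandt} exclude refinements as well. They do not tell us which principles a refinement stands for. The two classical normal-form refinements, perfect equilibrium \citep{selten} and proper equilibrium \citep{myerson}, rest instead on a story about mistakes. Mistakes are infinitesimal, they are independent across players, and everybody agrees on their relative sizes. This paper derives that story from conditions on choices. It characterizes both concepts exactly, for all finite games and any number of players.

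A refinement selects a non-empty set of Nash equilibria in every finite game. The first axiom on it is \textit{small worlds} (SW). Adding outsiders, who have no effect on the original players' payoffs, does not change what is selected for the original players.

The second axiom is \textit{pooling consistency} (PC). A player who chooses one strategy over another accepts a bet on what the others will do, namely the difference between the two payoffs. PC says that an outsider may accept any bet that is, in every contingency, at least as good as a positive combination of bets that the players have accepted.

To see what the third axiom asks, consider the following games.
\[
G^1:\ \begin{array}{c|cc} & L & R\\ \hline U & 1,0 & 1,1\\ D & 0,0 & 0,1\end{array}
\qquad\qquad
G^2:\ \begin{array}{c|cc} & L & R\\ \hline U & 1,0 & 0,1\\ D & 0,0 & 0,1\end{array}
\]
In $G^1$ the column player has no effect on the row player's payoff. In $G^2$ the row player faces the same decision, but it counts only if $L$ is played. \textit{Independence of irrelevant players} (IIP) says that the two games have the same solutions. Nash equilibrium violates IIP, since $(D,R)$ is an equilibrium of $G^2$ only.

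These three axioms already imply that every solution is a perfect equilibrium (Lemma \ref{lem:upper}). The fourth, \textit{delegation} (DEL), says that an individual who behaves just like a committee can take the committee's place. Theorem \ref{thm:perfect} states that perfect equilibrium is the unique refinement satisfying the four axioms. Theorem \ref{thm:proper} states that proper equilibrium is the unique refinement satisfying the first three, a weaker form of DEL, and an analogue of Crescenzi's independence of irrelevant strategies.

The difficulty is that PC and IIP impose only linear restrictions on the accepted bets, whereas perfection is a system of polynomial inequalities. The gap is closed by SW. Outsiders can be made to search for a root of a polynomial whose coefficients are bets, and SW guarantees that their game has a solution. The resulting intermediate value property forces a product of acceptable bets to be acceptable. Bets then behave like numbers in an ordered field, and the bet that pays one when a given strategy is played is that strategy's tremble.

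\paragraph{Related work.}
Nash equilibrium is axiomatized by \citet{pelegtijs}, \citet{norde}, \citet{voorneveld}, \citet{brandlbrandt} and \citet{crescenzi}, and correlated equilibrium by \citet{brandl}. I know of no earlier characterization of perfect or proper equilibrium by axioms that are free of trembles and beliefs.\footnote{One can try to save the consistency axiom of \citet{pelegtijs} by letting departing players leave their trembles behind, an idea that I recall being attributed to Aumann. Trembles are then part of the axiom.}

The program of axiomatizing refinements goes back to \citet{km}. \citet{gw2012,gw2025} show that, in generic extensive-form games, backward induction and invariance axioms lead to stable sets. Their backward induction axiom requires a solution to contain a quasi-perfect equilibrium, so it takes trembles as given. The results here concern weaker refinements, but they need no genericity and they obtain trembles as a conclusion. The SW axiom is the single-profile version of that of \citet{mertens}.

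The closest work is \citet{bbd2}, who characterize perfect and proper equilibria through lexicographic beliefs; see also \citet{gk} and \citet{halpern}. With more than two players they assume a common prior that is \textit{strongly independent}, that is, equivalent to a non-Archimedean product measure. Their axiom of stochastic independence on preferences \citep{bbd1}, which IIP resembles, is known to be too weak to deliver this property. Here beliefs are not primitives, and both the common prior and its product form are derived. \citet{kr} give a foundation for the independence of conditional beliefs that underlies sequential equilibrium, based on exchangeable replicas of an experiment.

Two devices are borrowed. Pooling the gambles accepted by different players is the idea behind the joint coherence of \citet{nau}. Auxiliary players who copy probabilities through matching-pennies games appear in \citet{dgp}, and \citet{gw2012} make similar use of outsiders.

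\paragraph{Paper structure.}
Section \ref{sec:prelim} fixes definitions. Section \ref{sec:ax} states the axioms and proves the two characterizations. Section \ref{sec:disc} discusses logical independence, extensive-form games, the domain, and the axioms used for Nash equilibrium.

\section{Preliminary definitions}\label{sec:prelim}
A \textbf{game} $G=\langle I,(S_i)_{i\in I},(u_i)_{i\in I}\rangle$ has a non-empty finite set of players, non-empty finite sets of pure strategies, and payoff functions $u_i:S\to\mathbb{R}$, where $S=\prod_i S_i$. Functions on $S$ are extended multilinearly to mixed profiles. A function \textbf{involves} player $j$ if changing $s_j$ alone sometimes changes its value. A function is regarded as defined in every game that contains the players it involves. The indicator of an event $E$ is $\one\{E\}$.

A player is a \textbf{spectator} if no other player's payoff involves her. A game $G'$ is an \textbf{extension} of $G$ if it contains the players of $G$, with the same strategy sets and payoff functions. The added players are \textbf{outsiders}. Their payoffs may involve anybody.

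A \textbf{binary player} $k$ has the strategies yes and no, and I write $\one_k=\one\{s_k=\text{yes}\}$. She \textbf{has the bet} $p$, where $p$ does not involve her, if her payoff is $p\,\one_k$.

The \textbf{advantages} of player $i$ at a mixed profile $\sigma$ are the functions
\[
s\mapsto u_i(a,s_{-i})-u_i(b,s_{-i}),\qquad a,b\in S_i,\quad \sigma_i(a)>0 .
\]
A function $p$ on $S$ is \textbf{endorsed} at $(G,\sigma)$ if some non-negative linear combination $q$ of the players' advantages at $\sigma$ satisfies $p(s)\ge q(s)$ for all $s\in S$.

A profile $\sigma$ is a Nash equilibrium if all advantages at $\sigma$ are non-negative when evaluated at $\sigma$. It is \textbf{perfect} if it is the limit of completely mixed profiles $\tau^n$ at which all advantages at $\sigma$ are non-negative \citep{selten}. I then say that $(\tau^n)$ \textbf{supports} $\sigma$. A completely mixed profile $\tau$ is $\varepsilon$-proper if, for all $i$ and $a,b\in S_i$,
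\[
u_i(a,\tau_{-i})<u_i(b,\tau_{-i})\quad\text{implies}\quad \tau_i(a)\le\varepsilon\,\tau_i(b).
\]
A profile is \textbf{proper} if it is the limit of $\varepsilon_n$-proper profiles with $\varepsilon_n\to0$. A tail of such a sequence supports its limit. Every game has an $\varepsilon$-proper profile for each $\varepsilon\in(0,1)$ \citep{myerson}.

A \textbf{refinement} is a mapping $\varphi$ that assigns to every game a non-empty set of its Nash equilibria, called solutions. The refinements that select all perfect and all proper equilibria are denoted by $\PE$ and $\PR$.

Three standard facts are used \citep[Chapter 2]{bpr}.
\begin{itemize}
\item[(R1)] A first-order sentence about ordered fields, with parameters in a real closed field $F$, holds in $F$ if and only if it holds in any given real closed extension of $F$.
\item[(R2)] An ordered field is real closed if its polynomials have the intermediate value property.
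\item[(R3)] Let $F$ be real closed, and order $F(t)$ so that $t$ is positive and smaller than every positive element of $F$. The real closure of $F(t)$ is the field of Puiseux series in $t$ over $F$ that are algebraic over $F(t)$. The sign of a series is that of its leading (lowest-order) coefficient.
\end{itemize}

\section{Axiomatic analysis}\label{sec:ax}
\subsection{Axioms}
The first three axioms are common to both characterizations.

\paragraph{Small worlds (SW).} \emph{If $G'$ is an extension of $G$, then $\varphi(G)$ is the set of restrictions of the profiles in $\varphi(G')$ to the players of $G$.}

\paragraph{Pooling consistency (PC).} \emph{Let $\sigma\in\varphi(G)$, let $G'$ extend $G$ by a single outsider $k$, and let $\sigma_k$ be a mixed strategy of $k$. If all advantages of $k$ at $(\sigma,\sigma_k)$ are endorsed at $(G,\sigma)$, then $(\sigma,\sigma_k)\in\varphi(G')$.}

In particular, an outsider may play a dominant strategy, and she may imitate a player whose decision problem she shares. If a lottery determines which player's problem she faces, she may plan to imitate each of them. PC is thus a sure-thing principle that runs across players.

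\paragraph{Independence of irrelevant players (IIP).} \emph{Suppose that $u_i$ does not involve player $j\neq i$, and let $a\in S_j$. If $G'$ is obtained from $G$ by replacing $u_i$ with $\one\{s_j=a\}\,u_i$, then $\varphi(G')=\varphi(G)$.}

Player $j$ determines whether $i$'s decision counts, but has no bearing on which decision is better.

\medskip
For the next axiom, a \textbf{delegation} in $G$ is a list $(i,C,f,K)$ with the following properties. Player $i$ is a spectator. The sets of players $C$ and $K$ are disjoint and do not contain $i$. The map $f$ sends $S_C=\prod_{j\in C}S_j$ onto $S_i$. The payoffs of the players in $K$ depend on $s_C$ only through $f(s_C)$. The \textbf{delegated game} is obtained by writing $s_i$ in place of $f(s_C)$ in those payoffs.

\paragraph{Delegation (DEL).} \emph{Let $\sigma\in\varphi(G)$ and let $(i,C,f,K)$ be a delegation in $G$. If $f(s_C)$ has distribution $\sigma_i$ under $\sigma$, then $\sigma$ is a solution of the delegated game.}

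The players in $K$ care only about the decision of the committee $C$. DEL says that the decision can be handed to an individual who has the same options and chooses among them in the same way.

\medskip
The last two axioms concern proper equilibrium. Call a delegation \textbf{stepwise} at $\sigma$ if one can list $S_i=\{a_1,\dots,a_m\}$, partition $C$ into $C_1,\dots,C_{m-1}$, and choose events $E_l\subseteq S_{C_l}$ such that:
\begin{itemize}
\item $f$ selects $a_l$ for the first $l$ at which $E_l$ occurs, and $a_m$ if there is none;
\item for each $l<m$, the probability $\sigma(E_l)$ is positive, and $G$ has a binary player with the bet $u_i(a_l,\cdot)-u_i(a_{l+1},\cdot)$ who says yes with probability $\sigma(E_l)$.
\end{itemize}
I call this binary player the \textbf{witness} for step $l$.

\paragraph{Stepwise delegation (SD).} \emph{DEL holds for delegations that are stepwise at $\sigma$.}

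SD is weaker than DEL. The committee now goes down a list, and each of its steps must agree with the choice of somebody who has $i$'s interests.

\paragraph{Conditional contraction (CC).} \emph{Let $\sigma\in\varphi(G)$, let $i$ be a player, and let $\emptyset\ne T\subseteq S_i$. Let $K$ be a set of spectators other than $i$ whose payoffs are zero whenever $s_i\notin T$. Form $G'$ by adding a player $c$ with strategy set $T$ and payoff $u_i(s_c,s_{-i})$, and by writing $s_c$ in place of $s_i$ in the payoffs of $K$. Then $\sigma$ is the restriction of a solution of $G'$.}

The spectators in $K$ care only about what $i$ does when she chooses within $T$. CC says that they may treat her as a player with the same preferences whose other strategies have been removed.

\subsection{The ring of bets}\label{sub:ring}
Throughout this subsection $\varphi$ satisfies SW, PC and IIP. Fix a game $G^0$, a solution $\sigma^0\in\varphi(G^0)$, and a countable real closed field $F\subset\mathbb{R}$ that contains the payoffs of $G^0$ and the coordinates of $\sigma^0$.

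We construct games $G^n$ and solutions $\sigma^n\in\varphi(G^n)$ such that $G^{n+1}$ extends $G^n$ and $\sigma^{n+1}$ restricts to $\sigma^n$. A function endorsed at one stage is then endorsed at all later stages. From now on, a \textbf{bet} is an $F$-valued function of the pure strategies of finitely many players. Each stage carries out one of the following tasks, and changes nothing if the task's hypothesis fails.

\begin{itemize}
\item[(T1)] \emph{Add a given finite system of binary outsiders with given bets, which may involve the current players and one another.} The current solution extends by SW.

\item[(T2)] \emph{Given a bet $p$ that does not involve $j$, and $a\in S_j$: if one of $p$ and $\one\{s_j=a\}p$ is endorsed, make the other endorsed.} By PC, add a binary outsider who has the endorsed bet and says yes. By IIP, the profile remains a solution when her bet is replaced with the other one.

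\item[(T3)] (Used only if SD holds.) \emph{Given a binary player $j$ who says no, and a bet $z$ that does not involve $j$: if $\pm(z-\one_j)$ are endorsed, add a binary player $c$ and make $\pm(z-\one_c)$ endorsed.} By PC, add four binary outsiders. Player $c$ has bet $0$ and says no. A witness has bet $0$ and says yes. Two players, forming $K$, have the bets $\pm(z-\one_j)$ and say yes. The delegation $(c,\{j\},\mathrm{id},K)$ is stepwise, with list (no, yes) and $E_1=\{s_j=\text{no}\}$. Apply SD.

\item[(T4)] (Used only if CC holds.) \emph{Given a player $i$ of $G^0$, distinct $a,b\in S_i$, and a bet $w$ that does not involve $i$, put $h=(1-w)\one\{s_i=a\}-w\one\{s_i=b\}$. If $\pm h$ are endorsed, add a player $c$ with strategy set $\{a,b\}$ and payoff $u_i(s_c,s_{-i})$, and make $\pm(\one\{s_c=a\}-w)$ endorsed.} By PC, add two binary outsiders who have the bets $\pm h$ and say yes. Apply CC to them, with $T=\{a,b\}$.
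\end{itemize}

In each case only the payoffs of newly added players are altered, so the resulting game extends the current one. Each stage gives rise to countably many tasks. We can therefore schedule them so that every task is attempted infinitely often, each time with new players.

Each player of this chain has a fixed mixed strategy. The expectation of a bet $p$ under these strategies is its \textbf{value} $\bar p$. Let $P$ be the set of bets that are endorsed at some stage. It has the following properties.
\begin{itemize}
\item[(P1)] $P$ is closed under addition and under multiplication by non-negative elements of $F$. If $p\in P$, then $\bar p\ge0$, because every $\sigma^n$ is a Nash equilibrium.
\item[(P2)] If $p$ does not involve $j$, then $p\in P$ if and only if $\one\{s_j=a\}p\in P$.
\item[(P3)] If a binary player with bet $p$ says yes with positive probability, then $p\in P$. If she says no with positive probability, then $-p\in P$. By (T1), every bet therefore lies in $P$ or in $-P$.
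\end{itemize}

Write $p\approx q$ if $\pm(p-q)\in P$, and let $A$ be the $F$-vector space of equivalence classes. Setting $p\le q$ when $q-p\in P$ defines a total order on $A$, compatible with addition and with positive scalars. Equivalent bets have the same value, and an element with positive value is positive. Let $x_{j,a}\in A$ be the class of $\one\{s_j=a\}$. Two bets are \textbf{disjoint} if no player is involved in both.

Bets can be copied. Given a bet $p$ and $\alpha<\beta$ in $F$, consider binary outsiders $r$ and $k$, put $z=\alpha+(\beta-\alpha)\one_r$, and let
\begin{equation}\label{eq:copy}
k\text{ have the bet }z-p,\qquad r\text{ have the bet }1-2\cdot\one_k .
\end{equation}
Suppose that $\alpha<\bar p<\beta$. If $k$ said yes for sure, then $r$ would say no for sure, and $k$'s bet would have value $\alpha-\bar p<0$. This is impossible in a Nash equilibrium. Likewise, $k$ does not say no for sure. Hence $z\approx p$ by (P3), and I call $z$ a \textbf{copy} of $p$. The argument also applies when $p$ involves other outsiders who are added together with $r$ and $k$. Since (T1) is repeated with new players, every class has a representative that involves nobody in any given finite set.

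\begin{lemma}\label{lem:ring}
There is a multiplication that makes $A$ a commutative $F$-algebra, and for which the class of $pq$ is the product of the classes whenever $p$ and $q$ are disjoint. The value is a homomorphism from $A$ to $\mathbb{R}$. Moreover, $x_{j,a}\,y\ge0$ if and only if $y\ge0$. In particular, $x_{j,a}$ is positive and is not a zero divisor.
\end{lemma}
\begin{proof}
First, if $p\approx0$ and $q$ is disjoint from $p$, then $pq\approx0$. Indeed, $q$ is a linear combination of products of indicators $\one\{s_j=a\}$ of distinct players whom $p$ does not involve, and (P2) can be applied to one factor at a time.

Define the product of two classes by multiplying disjoint representatives. To see that this is well defined, let $(p,q)$ and $(p',q')$ be disjoint pairs with $p\approx p'$ and $q\approx q'$. Choose $z\approx q$ disjoint from both $p$ and $p'$. The first paragraph gives $pq\approx pz\approx p'z\approx p'q'$. The ring axioms follow by choosing pairwise disjoint representatives. The value is multiplicative because disjoint bets are independent random variables.

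The equivalence is (P2), applied to a representative of $y$ that does not involve $j$. If $x_{j,a}y=0$, it gives $y\ge0$ and $-y\ge0$, so $y=0$. Taking $y=1$ shows that $x_{j,a}>0$.
\end{proof}

By Lemma \ref{lem:ring}, the class of any bet is its multilinear extension evaluated at $x=(x_{j,a})$. We do not yet know that the order is compatible with multiplication. This is the key step.

\begin{lemma}\label{lem:ivt}
The following statements hold in $A$.
\begin{itemize}
\item[(a)] If $Q$ is a polynomial with coefficients in $A$, $y_0\le y_1$, and $Q(y_0)\le0\le Q(y_1)$, then $Q(z)=0$ for some $z$ with $y_0\le z\le y_1$.
\item[(b)] If $0\le g\le h$, then $g=wh$ for some $w\in A$.
\item[(c)] If $g\ge0$ and $h\ge0$, then $gh\ge0$.
\end{itemize}
\end{lemma}
\begin{proof}
For part (a), write $Q(Y)=\sum_{e=0}^d q_eY^e$, and represent $y_0$, $y_1$ and the $q_e$ by bets. Take an integer $L>\max\{|\bar y_0|,|\bar y_1|\}$. By (T1), the following system of binary outsiders is added at some stage after all the players involved in these bets.
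\begin{itemize}
\item A player $r$. Put $z=L(2\cdot\one_r-1)$.
\item $d$ pairs as in \eqref{eq:copy}, with $\alpha=-2L$ and $\beta=2L$, which provide copies $z_1,\dots,z_d$ of $z$.
\item Players $k_1$, $k_2$, $k_3$, with the respective bets
\[
z-y_0,\qquad q_0+\sum_{e=1}^d q_e\,z_1\cdots z_e,\qquad z-y_1 .
\]
\end{itemize}
Let $H$ be the indicator of the event that $k_3$ says yes or both $k_1$ and $k_2$ say yes. Player $r$ has the bet $1-2H$. By Lemma \ref{lem:ring}, the class of $k_2$'s bet is $Q(z)$.

If $r$ says yes for sure, then $\bar z=L$, so $k_3$ says yes for sure and $r$'s bet has value $-1$. If $r$ says no for sure, then $\bar z=-L$, so $k_1$ and $k_3$ say no for sure and $r$'s bet has value $1$. Both cases contradict Nash equilibrium. Hence $r$ uses both strategies, and $\bar H=1/2$. So the events $H=1$ and $H=0$ both have positive probability. By (P3), they give, respectively,
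\begin{align*}
&z\ge y_1,\ \text{ or both } z\ge y_0\text{ and }Q(z)\ge0;\\
&z\le y_1,\ \text{ and either } z\le y_0\text{ or }Q(z)\le0 .
\end{align*}
It follows that $y_0\le z\le y_1$. By the first line, $z=y_1$ or $Q(z)\ge0$, so $Q(z)\ge0$ in either case. By the second, $z=y_0$ or $Q(z)\le0$, so $Q(z)\le0$ in either case. Thus $Q(z)=0$.

For part (b), apply (a) to $Q(Y)=hY-g$ between $0$ and $1$.

For part (c), suppose that $gh<0$. Take an integer $L>\bar g$, so that $L>g\ge0$. The polynomial $Q(Y)=hY$ satisfies $Q(g)<0\le Q(L)$. By (a), there is $z\ge g$ with $zh=0$. By (b), $g=wz$ for some $w$. But then $gh=wzh=0$, a contradiction.
\end{proof}

\subsection{Characterization}
The next two lemmas bound a refinement from above and from below.

\begin{lemma}\label{lem:upper}
Let $\varphi$ be a refinement that satisfies SW, PC and IIP.
\begin{itemize}
\item[(a)] $\varphi(G)\subseteq\PE(G)$ for all $G$.
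\item[(b)] If $\varphi$ also satisfies CC, then $\varphi(G)\subseteq\PR(G)$ for all $G$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\sigma\in\varphi(G)$, and build $A$ from $(G^0,\sigma^0)=(G,\sigma)$. Let $N$ be the ideal of nilpotent elements of $A$. By Lemma \ref{lem:ivt}(b), $0\le g\le h\in N$ implies $g\in N$, so the order passes to $A/N$. The ideal $N$ is also prime. Indeed, suppose that $gh\in N$. Changing signs and names, we may assume that $0\le g\le h$. Then $g=wh$, so $g^2=wgh\in N$ and $g\in N$. By Lemma \ref{lem:ivt}(c), $A/N$ is therefore an ordered integral domain containing $F$. Let $R$ be the real closure of its field of fractions.

For players $i$ of $G$, let $\tau_i(a)\in R$ be the image of $x_{i,a}$. Fix a rational $\varepsilon\in(0,1)$.
\begin{itemize}
\item The $\tau_i(a)$ sum to one over $a$. They are positive, because $x_{i,a}$ is positive and, not being a zero divisor, is not nilpotent.
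\item We have $|\tau_i(a)-\sigma_i(a)|\le\varepsilon$, because $x_{i,a}-\sigma_i(a)$ has value zero.
\item Every advantage at $\sigma$ is non-negative at $\tau$, because it belongs to $P$.
\end{itemize}
The existence of a profile with these properties is a first-order sentence with parameters in $F$. By (R1) it holds in $F$, and hence in $\mathbb{R}$. Since $\varepsilon$ is arbitrary, $\sigma$ is perfect. This proves (a).

For part (b), include the tasks (T4). Take distinct $a,b\in S_i$. By Lemma \ref{lem:ivt}(b), there is $w\in A$ with
\begin{equation}\label{eq:cond}
x_{i,a}=w\,(x_{i,a}+x_{i,b}).
\end{equation}
Represent $w$ by a bet that does not involve $i$. Then the bet $h$ in (T4) is equivalent to $0$. So the chain contains a player $c$ with strategy set $\{a,b\}$ and payoff $u_i(s_c,s_{-i})$ who plays $a$ with probability $\bar w$.

If $\bar w>0$, then $u_i(a,\cdot)-u_i(b,\cdot)$ is an advantage of $c$, and so $u_i(a,\tau_{-i})\ge u_i(b,\tau_{-i})$. If $\bar w=0$, then $w\le\varepsilon/(1+\varepsilon)$, and \eqref{eq:cond} gives $\tau_i(a)\le\varepsilon\tau_i(b)$. Hence $\tau$ is $\varepsilon$-proper in $R$. By (R1), there is a real $\varepsilon$-proper profile within $\varepsilon$ of $\sigma$.
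\end{proof}

\begin{lemma}\label{lem:lower}
Let $\varphi$ be a refinement that satisfies SW, PC and IIP.
\begin{itemize}
\item[(a)] If $\varphi$ satisfies DEL, then $\PE(G)\subseteq\varphi(G)$ for all $G$.
\item[(b)] If $\varphi$ satisfies SD, then $\PR(G)\subseteq\varphi(G)$ for all $G$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\sigma$ be perfect in case (a), and proper in case (b), in the game $G=\langle I,(S_i),(u_i)\rangle$. The plan is to find trembles for $\sigma$ inside $A$, to produce them by committees, and to replace the committees with the players of $G$.

Let $F$ contain the payoffs of $G$ and the coordinates of $\sigma$. Let $G^0$ consist of one binary player $j$ with bet $-1$. Its only solution has $j$ say no. Build $A$ from $G^0$, using no player of $I$. Include the tasks (T3), which are available in both cases because DEL implies SD. Let $t$ be the class of $\one_j$. Then $t>0$, $\bar t=0$, and $t$ is not a zero divisor.

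\medskip
\emph{Step 1: a real closed field.} The ring $B=A[1/t]$ contains $A$ and is totally ordered by the signs of numerators. Lemma \ref{lem:ivt}(a) holds in $B$, as one sees by rescaling the variable and the polynomial by powers of $t$.

An element $y\in A$ with $\bar y>0$ exceeds some positive rational $\delta$. By Lemma \ref{lem:ivt}(b), $\delta=wy$ for some $w$, so $y$ is invertible. A non-zero polynomial in $t$ over $F$ is a power of $t$ times an element with non-zero value, so it is invertible in $B$. Thus $B$ contains $F(t)$, ordered as in (R3).

By Zorn's lemma, choose a subfield $R$ of $B$ that is maximal among those that contain $F(t)$ and are algebraic over it. Suppose that a polynomial over $R$ changes sign between two points of $R$. Then so does one of its irreducible factors, which therefore has a root $z\in B$ between those points. The ring $R[z]$ is a field that is algebraic over $F(t)$, so $z\in R$. By (R2), $R$ is real closed. By (R3), we may identify it with the field of algebraic Puiseux series.

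If $y\in R$ and $0\le y\le1$, then $y\in A$. Indeed, $y=g/t^e$ with $g\in A$ and $0\le g\le t^e$, and Lemma \ref{lem:ivt}(b) applies. The value $\bar y$ is the constant term of the series $y$, since $y$ differs from that term by less than every positive rational.

\medskip
\emph{Step 2: trembles.} For every $\varepsilon>0$ there is a real, completely mixed profile within $\varepsilon$ of $\sigma$ at which all advantages at $\sigma$ are non-negative, and which in case (b) is $\varepsilon$-proper. By (R1), this statement also holds in $R$. Let $\tau$ be such a profile over $R$ for $\varepsilon=t$.

For each $i\in I$, list $S_i=\{a_1,\dots,a_m\}$ so that $\tau_i(a_1)\ge\dots\ge\tau_i(a_m)$. The list and its length depend on $i$. For $l<m$ put
\[
\rho_{i,l}=\frac{\tau_i(a_{l+1})+\dots+\tau_i(a_m)}{\tau_i(a_l)+\dots+\tau_i(a_m)} .
\]
Then $0<\rho_{i,l}\le1-1/m$ and, with the convention $\rho_{i,m}=0$,
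\begin{equation}\label{eq:stick}
\tau_i(a_l)=\rho_{i,1}\cdots\rho_{i,l-1}\,(1-\rho_{i,l}).
\end{equation}
In case (b), $t$-properness implies that the list is in weakly decreasing order of payoff against $\tau$. If $a_l$ is strictly better than $a_{l+1}$, then it is strictly better than all later strategies, and $\rho_{i,l}\le mt$. Thus, in case (b),
\begin{equation}\label{eq:order}
u_i(a_l,\tau_{-i})\ge u_i(a_{l+1},\tau_{-i}),\quad\text{with equality if }\bar\rho_{i,l}>0 .
\end{equation}

For $l<m$, the leading term of $\rho_{i,l}$ is $\gamma t^e$ with $\gamma>0$ and $e\ge0$ rational, and $\gamma<1$ if $e=0$. Substitute $(\kappa t)^q$ for $t$ in all the series, where $q$ is a common denominator of these exponents and $\kappa\in F$ is small and positive. This substitution is an order-preserving embedding of $R$ into itself that fixes $F$ and preserves constant terms. It therefore preserves the signs of the advantages, the equalities $\bar\tau_i(a)=\sigma_i(a)$, and \eqref{eq:stick}--\eqref{eq:order}. After the substitution, every leading exponent is an integer and every leading coefficient is less than one. So we may assume that
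\[
\rho_{i,l}=t^{e_{i,l}}\,v_{i,l},\qquad e_{i,l}\in\{0,1,2,\dots\},\quad v_{i,l}\in A,\quad 0<\bar v_{i,l}<1 .
\]

\emph{Step 3: committees.} Apply (T3) to a copy of $\one_j$. This shows that the chain has infinitely many binary players $c$ for whom $\one_c$ has class $t$. By \eqref{eq:copy} with $\alpha=0$ and $\beta=1$, it also has infinitely many binary players $r$ for whom $\one_r$ has class $v_{i,l}$. Choose pairwise disjoint groups $C_{i,l}$, each made of $e_{i,l}$ players of the first kind and one of the second.

Let $E_{i,l}$ be the event that not all members of $C_{i,l}$ say yes. Its indicator has class $1-\rho_{i,l}$, so its probability is $1-\bar\rho_{i,l}>0$. Put $C_i=\bigcup_l C_{i,l}$. Let $f_i:S_{C_i}\to S_i$ select $a_l$ for the first $l$ at which $E_{i,l}$ occurs, and $a_m$ if there is none. The map $f_i$ is onto. By \eqref{eq:stick}, the bet $\one\{f_i=a\}$ has class $\tau_i(a)$, and hence $f_i$ has distribution $\sigma_i$. Since the committees $C_i$ are disjoint, the bet $u_i(a,f_{-i})$ has class $u_i(a,\tau_{-i})$, where $f_{-i}=(f_{i'})_{i'\ne i}$.

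\medskip
\emph{Step 4: delegation.} If $\sigma_i(a)>0$, then $u_i(a,f_{-i})-u_i(b,f_{-i})\in P$ for all $b\in S_i$. Stop the chain at a stage at which all the committees are present and these finitely many bets are endorsed. By PC, add the players $i\in I$ one at a time, where $i$ has strategy set $S_i$ and payoff $u_i(s_i,f_{-i})$, and plays $\sigma_i$.

In case (b), also add witnesses. The witness for $(i,l)$ has the bet $u_i(a_l,f_{-i})-u_i(a_{l+1},f_{-i})$ and says yes with probability $1-\bar\rho_{i,l}$. By \eqref{eq:order}, her advantages lie in $P$. So PC applies, provided that the chain was stopped late enough.

Now go through the players $i\in I$ in any order, skipping those with a single strategy. At $i$'s turn, use the delegation $(i,C_i,f_i,K_i)$, where $K_i$ consists of the other players of $I$ and their witnesses, if any. This is a delegation: $i$ is still a spectator, and the payoffs of $K_i$ depend on $s_{C_i}$ only through $f_i$. In case (b) it is stepwise, because the earlier turns have made the same substitutions in $i$'s payoff and in her witnesses' bets. By DEL or SD, the profile remains a solution after each turn.

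At the end, every $i\in I$ has payoff $u_i(s_i,s_{-i})$, so the final game is an extension of $G$. Its solution restricts to $\sigma$, and SW gives $\sigma\in\varphi(G)$.
\end{proof}

The main results follow.

\begin{theorem}\label{thm:perfect}
A refinement $\varphi$ satisfies SW, PC, IIP and DEL if and only if $\varphi(G)=\PE(G)$ for all $G$.
\end{theorem}
\begin{proof}
Lemmas \ref{lem:upper}(a) and \ref{lem:lower}(a) give the ``only if'' part. For the converse, let $(\tau^n)$ support $\sigma$ in $G$.

\emph{SW.} Given an extension of $G$, fix the original players at $\tau^n$ and choose a $1/(n+1)$-proper profile of the resulting game among the outsiders. A subsequence of the combined profiles converges and supports its limit, which restricts to $\sigma$. Conversely, a supporting sequence in the extension restricts to a supporting sequence in $G$.

\emph{PC.} Every endorsed function is non-negative at each $\tau^n$. So any completely mixed sequence converging to $\sigma_k$ can be used for the outsider.

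\emph{IIP.} At a completely mixed profile $\tau$, the change of payoff multiplies $i$'s advantages by $\tau_j(a)>0$. The two games thus have the same supporting sequences.

\emph{DEL.} Replace $\tau^n_i$ with the distribution of $f$ under $\tau^n_C$. It is completely mixed because $f$ is onto, and it converges to $\sigma_i$. Since $i$ is a spectator in $G$, every pure strategy of every player earns against the new profile in the delegated game what it earned against $\tau^n$ in $G$.
\end{proof}

\begin{theorem}\label{thm:proper}
A refinement $\varphi$ satisfies SW, PC, IIP, SD and CC if and only if $\varphi(G)=\PR(G)$ for all $G$.
\end{theorem}
\begin{proof}
Lemmas \ref{lem:upper}(b) and \ref{lem:lower}(b) give the ``only if'' part. For the converse, let $\tau^n$ be $\varepsilon_n$-proper, with $1>\varepsilon_n\to0$, and let $(\tau^n)$ support $\sigma$. The arguments for SW and IIP are as in Theorem \ref{thm:perfect}.

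\emph{PC.} Every strategy in the support of $\sigma_k$ is a best reply to $\tau^n$. Let $\nu_n(a)$ be the number of strategies of $k$ that are strictly better than $a$ against $\tau^n$. Let $\tau^n_k(a)$ be proportional to $\sigma_k(a)+\varepsilon_n^{1+\nu_n(a)}$. Then $(\tau^n,\tau^n_k)$ is $\varepsilon_n$-proper and converges to $(\sigma,\sigma_k)$.

\emph{CC.} Let $c$ play $\tau^n_i$ conditioned on $T$. This satisfies the $\varepsilon_n$-properness condition for $c$, who has the same payoffs as $i$. The expected payoffs of the players in $K$ are divided by $\tau^n_i(T)>0$, and those of the others are unchanged. Take a convergent subsequence.

\emph{SD.} Replace $\tau^n_i$ with the distribution $\tilde\tau^n_i$ of $f$ under $\tau^n_C$. As in the proof for DEL, no expected payoff changes, so only $i$'s properness condition needs checking. Each witness says yes with positive probability, so $a_1,\dots,a_m$ are in weakly decreasing order of payoff against $\tau^n$. Suppose that $a_l$ is strictly better than $a_{l'}$. Then $l<l'$, and for some $h$ with $l\le h<l'$ the witness for step $h$ has a bet that is strictly positive at $\tau^n$. She therefore says yes for sure in $\sigma$, so $\sigma(E_h)=1$. Moreover,
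\[
\frac{\tilde\tau^n_i(a_{l'})}{\tilde\tau^n_i(a_l)}\le\frac{1-\tau^n(E_h)}{\tau^n(E_l)} .
\]
There are finitely many pairs $(l,h)$ with $\sigma(E_h)=1$, and for each of them the right-hand side tends to zero because $\sigma(E_l)>0$. Hence $\sigma$ is proper in the delegated game.
\end{proof}

Lemmas \ref{lem:upper}(a) and \ref{lem:lower}(b) also show that every refinement satisfying SW, PC, IIP and SD lies between proper and perfect equilibrium.

\section{Discussion}\label{sec:disc}
\subsection{Logical independence}
None of the four axioms of Theorem \ref{thm:perfect} can be dropped. Each example below satisfies three of them and differs from $\PE$, so it violates the fourth. I do not claim that the five axioms of Theorem \ref{thm:proper} are independent.

\begin{example}[Without IIP]
The Nash equilibrium correspondence satisfies SW, PC and DEL. This follows from the arguments for Theorem \ref{thm:perfect} with $\tau^n=\sigma$, letting outsiders play a Nash equilibrium among themselves. \qed
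\end{example}

\begin{example}[Without DEL]
By Theorem \ref{thm:proper}, $\PR$ satisfies SW, PC and IIP. It differs from $\PE$ \citep{myerson}. \qed
\end{example}

\begin{example}[Without PC]
Select $\sigma$ if each player has her own completely mixed sequence, converging to $\sigma$, along which her advantages are non-negative. The arguments for SW, IIP and DEL apply player by player. Now let $j$ and $j'$ be binary players with bet $-1$, and let two more players have the bets $\one_j-2\cdot\one_{j'}$ and $\one_{j'}-2\cdot\one_j$. The profile in which only these last two say yes is selected, but it is not perfect. Without PC, players may disagree about trembles. \qed
\end{example}

\begin{example}[Without SW]\label{ex:complex}
Consider profiles $\tau$ whose coordinates are Puiseux series in $t$ with \emph{complex} coefficients and non-negative exponents, summing to one for each player. Select $\sigma$ if there is such a $\tau$ for which:
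\begin{itemize}
\item each $\tau_i(a)$ has constant term $\sigma_i(a)$ and a real, positive leading coefficient;
\item each advantage at $\sigma$, evaluated at $\tau$, is zero or has a leading coefficient with positive real part.
\end{itemize}
Every selected profile is a Nash equilibrium, and every perfect equilibrium is selected, by (R1) and (R3). The series allowed in the second condition are closed under addition, and under multiplication and division by series with a real, positive leading coefficient. So PC, IIP and DEL hold by the arguments for Theorem \ref{thm:perfect}.

Consider five binary players. Player $j$ has bet $-1$ and says no. Players $r_1$ and $r_2$ have bet $0$ and mix evenly; put $z_e=2\cdot\one_{r_e}-1$. The fourth player has the bet $z_1-z_2$ and mixes evenly. The fifth has the bet $-z_1z_2-\one_j$ and says yes. This profile is not perfect: along a supporting sequence $z_1$ and $z_2$ would have equal expectations, which makes the last bet negative. Yet it is selected, with $\tau_j(\text{yes})=t^2$ and $\tau_{r_e}(\text{yes})=(1+t\sqrt{-1})/2$. Without SW, trembles need not be real. \qed
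\end{example}

\subsection{Extensive-form games}
The perfect equilibria of an extensive-form game with perfect recall are the perfect equilibria of its agent normal form \citep{selten}. Theorem \ref{thm:perfect} therefore characterizes them once each information set is treated as a player. For generic payoffs they are exactly the strategy profiles of sequential equilibria \citep{blumezame}, so in that case the four axioms also single out sequential equilibrium behavior.

\subsection{Domain}
The axioms are applied only to finite games, since the infinite chain of Section \ref{sub:ring} is just a way of recording finitely many applications at a time. The number of players, however, must be allowed to vary, as it is in \citet{pelegtijs} and \citet{gw2025}. I do not know whether comparable characterizations exist for a fixed set of players. As in \citet{gw2025}, solutions are assumed to be Nash equilibria. The theorems identify what must be added to that assumption.

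\subsection{Other axioms from the existing literature}
Both refinements violate the contraction and expansion axioms of \citet{crescenzi}, when these are applied to the removal of pure strategies from finite games. Consider the game below, which shows the row player's payoffs. The column player always gets zero.
\[
\begin{array}{c|ccc} & L & M & R\\ \hline U & 1 & 0 & 0\\ D & 0 & 1 & 0\end{array}
\]
The profile $(D,R)$ is proper, but it is not even perfect once $M$ is removed. This violates independence of irrelevant strategies. The game without $M$ is obtained by merging $\{U,D\}\times\{R\}$ with $\{D\}\times\{L,R\}$, and $(D,R)$ is proper in both of these. This violates merging consistency.

In both cases, a strategy that is not played still affects another player's choice. CC and PC express contraction and expansion in a way that respects this effect. CC restricts the strategy set of a new player, while the original player keeps all of hers. PC combines decisions made within one game, against the same opponents.

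\begin{thebibliography}{99}

\bibitem[Basu et al.(2006)]{bpr}
Basu, S., R. Pollack, and M.-F. Roy (2006). \emph{Algorithms in Real Algebraic Geometry}, 2nd ed. Springer.

\bibitem[Blume et al.(1991a)]{bbd1}
Blume, L., A. Brandenburger, and E. Dekel (1991a). Lexicographic probabilities and choice under uncertainty. \emph{Econometrica} 59, 61--79.

\bibitem[Blume et al.(1991b)]{bbd2}
Blume, L., A. Brandenburger, and E. Dekel (1991b). Lexicographic probabilities and equilibrium refinements. \emph{Econometrica} 59, 81--98.

\bibitem[Blume and Zame(1994)]{blumezame}
Blume, L., and W. Zame (1994). The algebraic geometry of perfect and sequential equilibrium. \emph{Econometrica} 62, 783--794.

\bibitem[Brandl(2026)]{brandl}
Brandl, F. (2026). Axioms for correlated equilibrium. arXiv:2607.06282.

\bibitem[Brandl and Brandt(2024)]{brandlbrandt}
Brandl, F., and F. Brandt (2024). An axiomatic characterization of Nash equilibrium. \emph{Theoretical Economics} 19, 1473--1504.

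\bibitem[Crescenzi(2025)]{crescenzi}
Crescenzi, M. (2025). A choice-based axiomatization of Nash equilibrium. arXiv preprint.

\bibitem[Daskalakis et al.(2009)]{dgp}
Daskalakis, C., P. Goldberg, and C. Papadimitriou (2009). The complexity of computing a Nash equilibrium. \emph{SIAM Journal on Computing} 39, 195--259.

\bibitem[Govindan and Klumpp(2002)]{gk}
Govindan, S., and T. Klumpp (2002). Perfect equilibrium and lexicographic beliefs. \emph{International Journal of Game Theory} 31, 229--243.

\bibitem[Govindan and Wilson(2012)]{gw2012}
Govindan, S., and R. Wilson (2012). Axiomatic equilibrium selection for generic two-player games. \emph{Econometrica} 80, 1639--1699.

\bibitem[Govindan and Wilson(2025)]{gw2025}
Govindan, S., and R. Wilson (2025). Axiomatic equilibrium selection in generic extensive-form games. arXiv:2504.16908.

\bibitem[Halpern(2009)]{halpern}
Halpern, J. (2009). A nonstandard characterization of sequential equilibrium, perfect equilibrium, and proper equilibrium. \emph{International Journal of Game Theory} 38, 37--49.

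\bibitem[Kohlberg and Mertens(1986)]{km}
Kohlberg, E., and J.-F. Mertens (1986). On the strategic stability of equilibria. \emph{Econometrica} 54, 1003--1037.

\bibitem[Kohlberg and Reny(1997)]{kr}
Kohlberg, E., and P. Reny (1997). Independence on relative probability spaces and consistent assessments in game trees. \emph{Journal of Economic Theory} 75, 280--313.

\bibitem[Mertens(1992)]{mertens}
Mertens, J.-F. (1992). The small worlds axiom for stable equilibria. \emph{Games and Economic Behavior} 4, 553--564.

\bibitem[Myerson(1978)]{myerson}
Myerson, R. (1978). Refinements of the Nash equilibrium concept. \emph{International Journal of Game Theory} 7, 73--80.

\bibitem[Nau and McCardle(1990)]{nau}
Nau, R., and K. McCardle (1990). Coherent behavior in noncooperative games. \emph{Journal of Economic Theory} 50, 424--444.

\bibitem[Norde et al.(1996)]{norde}
Norde, H., J. Potters, H. Reijnierse, and D. Vermeulen (1996). Equilibrium selection and consistency. \emph{Games and Economic Behavior} 12, 219--225.

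\bibitem[Peleg and Tijs(1996)]{pelegtijs}
Peleg, B., and S. Tijs (1996). The consistency principle for games in strategic form. \emph{International Journal of Game Theory} 25, 13--34.

\bibitem[Selten(1975)]{selten}
Selten, R. (1975). Reexamination of the perfectness concept for equilibrium points in extensive games. \emph{International Journal of Game Theory} 4, 25--55.

\bibitem[Voorneveld(2019)]{voorneveld}
Voorneveld, M. (2019). An axiomatization of the Nash equilibrium concept. \emph{Games and Economic Behavior} 117, 316--321.

\end{thebibliography}

\end{document}
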